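\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\E}{\mathcal E}
\newcommand{\spn}{\operatorname{span}}

\title[Generating Sets and Perfect Norms]{Anti-Bisectional Curvature, Generating Sets\\ and Perfect Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a convex body in $\R^n$. It is called \textit{generating} if every non-empty intersection of translates of $K$ is a Minkowski summand of $K$. We determine all centrally symmetric generating bodies, without any regularity hypothesis. They are the direct sums of bodies of dimension at most two and of bodies with positively curved $C^{2,1}$ boundary that satisfy a Ma--Trudinger--Wang condition. Under the correspondence of Khan and Zhang \cite{KZ}, this condition says that the K\"ahler metrics defined by the boundary have non-positive orthogonal anti-bisectional curvature. We also show that in dimension at least three, every generating body with $C^1$ boundary has $C^{2,1}$ boundary, and that this is optimal.

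As an application, we solve Eggleston's problem for strictly convex norms. In dimension at least three, the diametrically complete sets of such a norm all have constant width if and only if its unit sphere is a positively curved $C^{2,1}$ hypersurface satisfying the same curvature condition.
\end{abstract}

\section{Introduction}

Bodies of constant width are among the oldest objects of convex geometry. In Euclidean space, they are exactly the sets which are \textit{diametrically complete}, meaning that no point can be added without increasing the diameter. In 1965, Eggleston \cite{Egg} showed that this equivalence fails for some norms. The norms for which it holds are now called \textit{perfect}, and the task of describing them is known as Eggleston's problem \cite{MS}.

The Euclidean result comes from an intersection property of the ball. A convex body $K$ is \textit{generating} if, for every non-empty intersection $M$ of translates of $K$, there is a convex set $L$ with $M+L=K$. Maehara \cite{Mae} and Sallee \cite{Sal} related this property to constant width, and Balashov and Polovinkin \cite{BP} made it the basis of a theory of strongly convex sets. Planar convex bodies and ellipsoids are generating, as are their direct sums. This leads to a second classification problem: which convex bodies are generating?

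Previous answers concern two extreme classes of bodies. For polytopes, McMullen, Schneider and Shephard \cite{MSS} showed that the centrally symmetric examples are the direct sums of polygons and segments, and Bui \cite{Bui} proved that generating polytopes are strongly monotypic. For sets assumed to have a smooth boundary, Ivanov \cite{Iva} gave a criterion and a stability result. For general bodies, Karasev \cite{Kar} showed that it suffices to intersect two translates. He also proved that a strictly convex norm with unit ball $K$ is perfect exactly when $K\cap(K+z)$ is a summand of $K$ for all $\|z\|\le1$. To our knowledge, neither the centrally symmetric generating bodies nor the strictly convex perfect norms have been determined.

\subsection{Our Results}

Khan and Zhang \cite{KZ} studied transport costs $\Psi(x-y)$ through the Hessian metric of $\Psi$. They identified the Ma--Trudinger--Wang (MTW) tensor with a K\"ahler curvature, and $c$-convexity with convexity in the dual coordinates. We apply this idea to a function $\Psi$ whose graph is part of $\partial K$, for which the dual coordinates are the Gauss map.

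If $\partial K$ is $C^2$ and $p$ is an outer normal vector, let $\II_p$ denote $|p|$ times the second fundamental form at the corresponding point. This is a quadratic form on $p^\perp$. We set $\II_0=0$.

\begin{definition*}[MTW body]
A convex body $K\subset\R^n$ is an \emph{MTW body} if $\partial K$ is of class $C^{2,1}$, its principal curvatures are positive, and for each $z\neq0$ the function
\begin{equation}\label{mtw}
p\longmapsto \II_p(z,z)\quad\text{is convex on the hyperplane } z^\perp .
\end{equation}
\end{definition*}

For $C^4$ boundaries, \eqref{mtw} is the non-positivity of the orthogonal anti-bisectional curvature (Proposition \ref{dictionary}). Our main result is the following classification.

\begin{theorem*}
A centrally symmetric convex body is generating if and only if it is a direct sum of MTW bodies and bodies of dimension at most two.
\end{theorem*}

The proof rests on a regularity theorem, for which symmetry is not needed.

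\begin{theorem*}
Let $n\ge3$. A convex body in $\R^n$ with $C^1$ boundary is generating if and only if it is an MTW body.
\end{theorem*}

The new point is that the intersection property itself produces the splitting, the second derivatives and the positivity of the curvature. For boundaries that are assumed to be highly regular, criteria of this type go back to Ivanov \cite{Iva} and, in the language of optimal transport, to Loeper \cite{Loe}.

\subsubsection{Applications to Normed Spaces}
These results settle Eggleston's problem in the strictly convex case. All norms in dimensions one and two are perfect, so we assume $n\geq 3$.

\begin{theorem*}
For a strictly convex norm on $\R^n$ with $n\ge3$ and unit ball $K$, the following are equivalent: the norm is perfect; $K$ is generating; $K$ is an MTW body.
\end{theorem*}

We do not classify the perfect norms that fail to be strictly convex, nor the generating bodies that are neither symmetric nor $C^1$.

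\subsection{Layout of the Paper}
Section 2 collects what we need about summands and the MTW tensor. Section 3 transfers the correspondence of \cite{KZ} to convex hypersurfaces. The first two theorems are proved in Section 4. The third is proved in Section 5, which also contains examples. Section 6 lists some remaining problems.

\subsection{Notation}
A convex body is a compact convex set with non-empty interior. We write $h_M$ for the support function of $M$, and $h=h_K$. The face of $K$ with outer normal $p$ is
\[F(p)=\{x\in K: p\cdot x=h(p)\}.\]
If $K$ is strictly convex and $p\ne0$, this is a single point $x(p)=\nabla h(p)$, which depends continuously on $p$. A direct sum is a Minkowski sum of sets lying in complementary subspaces. The Euclidean norm is $|\cdot|$, and $C$ denotes a positive constant that may change from line to line.

\section{Background on generating sets and the MTW tensor}

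\subsection{Summands and Cones of Normals}
Whenever $K\cap(K-z)$ is non-empty, define
\[
D_z=h-h_{K\cap(K-z)},\qquad S_z=\{p: D_z(p)=0\}.
\]
The set $S_z$ is a closed cone. It consists of those $p$ for which some $x\in F(p)$ satisfies $x+z\in K$.

We will use the classical fact that convex bodies of dimension at most two are generating (see \cite{BP} and \cite[Section 3.2]{Sch}). The other facts we need are elementary; compare \cite{Kar}.

\begin{lemma}\label{basic}
Let $K$ be a convex body.
\begin{enumerate}
\item If $K$ is generating, then each $D_z$ is sublinear and each $S_z$ is convex.
\item If $K$ is strictly convex and each $S_z$ is convex, then $K$ is generating.
\item A direct sum is generating if and only if each of its factors is.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K=(K\cap(K-z))+L$, then $D_z=h_L$. Since $D_z\ge0$, its zero set is convex. This proves (1).

For (2), let $M=\bigcap_{a\in A}(K-a)$, where we may take $A$ compact. A point is a summand, so assume that $M$ is not a point. By strict convexity, it then has interior points. Let $p\ne0$, and let $b\in M$ maximize $p$. The Lagrange multiplier rule for convex constraints gives a finite sum $p=\sum p_i$, where $p_i$ is an outer normal of $K$ at $b+a_i$ and $a_i\in A$.

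For any $b'\in M$ we have $b'+a_i\in K$, so $p_i\in S_{b'-b}$. Hence $p\in S_{b'-b}$, which shows that $M-b+x(p)\subset K$. The convex set $L=\{t:M+t\subset K\}$ therefore satisfies $h_L\ge h-h_M$, and $M+L=K$.

For (3), an intersection of translates of a direct sum is a direct sum of such intersections. A Minkowski decomposition can be projected onto each factor, and decompositions of the factors can be added.
\end{proof}

\subsection{The MTW Tensor of a $\Psi$-Cost}
Let $\Psi(u)$ be a $C^4$ function with positive definite Hessian. For a vector $\xi$ and a covector $\eta$, the MTW tensor \cite{MTW} of the cost $\Psi(x-y)$ is
\begin{equation}\label{tensor}
\mathfrak S(\xi,\eta)=(\Psi_{ija}\Psi^{ab}\Psi_{brs}-\Psi_{ijrs})\Psi^{rk}\Psi^{sl}\xi^i\xi^j\eta_k\eta_l .
\end{equation}
The function $\Psi$ is also the potential of a K\"ahler metric on the tube over its domain. Khan and Zhang \cite{KZ} proved that $\mathfrak S$ is twice the anti-bisectional curvature of this metric. The \textit{orthogonal} anti-bisectional curvature is its restriction to pairs with $\eta(\xi)=0$. They also showed that $c$-segments are the geodesics of the dual connection, that is, the straight segments in the coordinates $\theta=\nabla\Psi(u)$.

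Replacing a cost by its negative reverses the sign of $\mathfrak S$. The condition relevant here is $\mathfrak S\le0$ on orthogonal pairs, which is $MTW(0)$ for the cost $-\Psi(x-y)$. Loeper \cite{Loe} characterized $MTW(0)$ by the $c$-convexity of certain sublevel sets. A differential proof was given by Kim and McCann \cite{KM}, and versions for $C^2$ costs by Loeper and Trudinger \cite{LT}.

\section{Hessian metrics on the boundary of a convex body}

Choose orthonormal coordinates $\R^n=\R^{n-1}\times\R$. The \textit{graph function} of $K$ in these coordinates is
\[\Psi(u)=\min\{t:(u,t)\in K\}.\]
Suppose that $\partial K$ is $C^1$. Then $\Psi$ is $C^1$ on the interior of its domain, and $\theta=\nabla\Psi(u)$ takes every value in $\R^{n-1}$. The outer normal at $(u,\Psi(u))$ is $(\theta,-1)$.

For $z=(v,t)$, the slice of $S_z$ at height $-1$ is the image under $\nabla\Psi$ of the set
\[\{u:\Psi(u+v)-\Psi(u)\le t\}.\]
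So convexity of $S_z$ means that this set is convex in the dual coordinates. This is Loeper's property for the cost $-\Psi$.

When $\partial K$ is $C^2$ with positive curvature, we regard the Hessian as a function of the dual coordinates, $V(\theta)=D^2\Psi(u)$. Then
\begin{equation}\label{chart}
\II_{(\theta,-1)}(z,z)=V(\theta)(\xi,\xi)\qquad\text{for } z=(\xi,\xi\cdot\theta).
\end{equation}
The vector $z$ stays fixed as $\theta$ moves orthogonally to $\xi$. Hence \eqref{mtw} says that, in every coordinate system, $V(\xi,\xi)$ is convex along the lines with direction $\eta\perp\xi$. If $\Psi$ is $C^4$, applying $\partial/\partial\theta_k=\Psi^{kr}\partial/\partial u^r$ twice and comparing with \eqref{tensor} gives
\[\partial_\eta^2V(\xi,\xi)=-\mathfrak S(\xi,\eta).\]
We have obtained the following.

\begin{proposition}\label{dictionary}
A body with positively curved $C^4$ boundary is an MTW body if and only if the K\"ahler metric of each of its graph functions has non-positive orthogonal anti-bisectional curvature.
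\end{proposition}

\section{Generating sets and the curvature condition}

\subsection{MTW Bodies Are Generating}
We first adapt the argument of \cite{KM} to closed hypersurfaces of class $C^{2,1}$.

\begin{proposition}\label{sufficient}
Every MTW body is generating.
\end{proposition}

\begin{proof}
The support function is locally $C^{2,1}$ away from the origin. Its Hessian annihilates $p$ and is inverse to $\II_p$ on $p^\perp$. Thus, for $\xi\perp p$,
\begin{equation}\label{legendre}
\II_p(\xi,\xi)=\max_\eta\,\bigl[2\eta\cdot\xi-D^2h(p)(\eta,\eta)\bigr],
\end{equation}
and the maximum is attained when $D^2h(p)\eta=\xi$.

Suppose that $D^2h$ is differentiable at $p$, that $\xi=D^2h(p)\eta$, and that $q\perp\xi$. For small $t>0$, \eqref{legendre} and \eqref{mtw} give
\[
2\eta\cdot\xi-D^2h(p+tq)(\eta,\eta)\le\II_{p+tq}(\xi,\xi)\le\II_p(\xi,\xi)+t\,\II_q(\xi,\xi),
\]
with equality at $t=0$. Therefore
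\begin{equation}\label{third}
\II_q(\xi,\xi)+D^3h(p)(\eta,\eta,q)\ge0 .
\end{equation}

Place the origin inside $K$, and let $\rho$ be the gauge function of $K$. Fix $z\neq0$. On the half-space $H=\{p:p\cdot z<0\}$, define $\lambda(p)>0$ by
\[\rho(x')=1,\qquad x'=x(p)+\lambda(p)z.\]
The normal $p'=\nabla\rho(x')$ satisfies $p'\cdot z>0$, so $\lambda$ is locally $C^{1,1}$. By strict convexity, $S_z\setminus\{0\}=\{p\in H:\lambda(p)\ge1\}$.

Consider a segment $p_t=p_0+t\eta$ in $H$ whose line misses the origin, and along which $D^2h$ is differentiable at almost every point. Almost every segment has these properties. Put $\xi=D^2h(p_t)\eta\ne0$. Differentiating $\rho(x')=1$ twice gives
\[
p'\cdot(\xi+\dot\lambda z)=0,\qquad
-\ddot\lambda\,p'\cdot z=\II_{p'}(\xi+\dot\lambda z,\xi+\dot\lambda z)+D^3h(p_t)(\eta,\eta,p').
\]
Let $q$ be the orthogonal projection of $p'$ onto $\xi^\perp$. The first identity shows that $|q-p'|\le C|\dot\lambda|$. Since $\II$ is Lipschitz and $D^3h$ is bounded on the segment, the second identity and \eqref{third} yield $\ddot\lambda\le C|\dot\lambda|$ almost everywhere.

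By Gronwall's inequality, once $\dot\lambda$ is negative it stays negative. Hence $\lambda$ attains its minimum at an endpoint. By continuity this holds for every segment in $H$, so $S_z$ is convex. Lemma \ref{basic}(2) completes the proof.
\end{proof}

\subsection{Regularity of Generating Sets}
In this subsection, $n\ge3$ and $K$ is a generating body with $C^1$ boundary. We will only use the convexity of the cones $S_z$ for small $z$.

For $x\in\partial K$, let $\Psi_x$ be the graph function in coordinates centered at $x$, with the inner normal as vertical direction. Set
\[
\omega(s)=\max\{\Psi_x(v)+\Psi_x(-v): x\in\partial K,\ |v|\le s\}.
\]
For small $s>0$, this is positive and non-decreasing. Since the unit normal is uniformly continuous, $\omega(s)/s\to0$ as $s\to0$.

\begin{lemma}\label{inside}
For all sufficiently small $z$, the following hold.
\begin{enumerate}
\item If $p\ne0$ and $p\cdot z\le-\omega(|z|)\,|p|$, then $F(p)+z\subset K$.
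\item If $p$ is an interior point of $S_z$, then $F(p)+z\subset K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the point $x+z$ lies on or above the graph of $\Psi_x$ for each $x\in F(p)$.

For (2), fix $q$. For small $t>0$ there is a point $x_t\in F(p+tq)$ with $x_t+z\in K$. Every limit point of $x_t$ as $t\to0$ maximizes $q$ over $F(p)$. So $F(p)\cap(K-z)$ and $F(p)$ have the same support function.
\end{proof}

Now let $\Psi$ be any graph function, and consider its Bregman divergence
\[B(u,v)=\Psi(u+v)-\Psi(u)-\nabla\Psi(u)\cdot v.\]
Suppose that $\theta=\nabla\Psi(u)$ satisfies $|\theta|\le1$ and that $v$ is small. The vector $z=(v,\theta\cdot v+2\omega(2|v|))$ has length at most $2|v|$. Lemma \ref{inside}(1) then shows that $u+v$ is in the domain of $\Psi$ and that
\begin{equation}\label{bound}
0\le B(u,v)\le2\omega(2|v|).
\end{equation}
For small $s>0$, write
\[\Omega=\omega(8s),\qquad \delta=\Omega/s,\]
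and take $s$ small enough that $\delta\le1/100$. The convex function $B(u,\cdot)$ lies between $0$ and $2\Omega$ on the ball of radius $4s$. Consequently,
\begin{equation}\label{lip}
B(u,\cdot)\text{ is $\delta$-Lipschitz on }\{|v|\le2s\}\quad\text{whenever }|\nabla\Psi(u)|\le1.
\end{equation}

The convexity of $S_z$ lets us move the dual coordinate almost orthogonally to $v$ while keeping control of $B$.

\begin{lemma}\label{slide}
Suppose that $|\nabla\Psi(u)|\le1/2$ and $|v|\le2s$. If $\eta=\nabla\Psi(u')-\nabla\Psi(u)$ satisfies
\[0<|\eta|\le1/4,\qquad \eta\cdot v\le-8\Omega|\eta|,\]
then $B(u',v)\le B(u,v)-\eta\cdot v$.
\end{lemma}

\begin{proof}
Let $\theta=\nabla\Psi(u)$, $t=\Psi(u+v)-\Psi(u)$ and $z=(v,t)$. Then $|z|\le8s$ and $(\theta,-1)\in S_z$. The point $\hat\theta=\theta+\eta/(4|\eta|)$ satisfies $|\hat\theta|\le3/4$ and
\[
(\hat\theta,-1)\cdot z=\frac{\eta\cdot v}{4|\eta|}-B(u,v)\le-2\Omega<-\Omega\,|(\hat\theta,-1)|.
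\]
By Lemma \ref{inside}(1), $(\hat\theta,-1)$ is an interior point of $S_z$. Since $S_z$ is convex, so is $(\theta+\eta,-1)$. Lemma \ref{inside}(2) now gives $\Psi(u'+v)-\Psi(u')\le t$, which is the claim.
\end{proof}

Two such moves, with slightly different vectors $v$, produce an arbitrary small displacement. This is where the hypothesis $n\ge3$ enters.

\begin{lemma}\label{compare}
If $|\nabla\Psi(u)|\le1/4$, $|\nabla\Psi(u')|\le1/4$ and $|v|=s$, then
\[
|B(u',v)-B(u,v)|\le C\,\Omega\,\bigl(|\nabla\Psi(u')-\nabla\Psi(u)|^{1/2}+\delta\bigr).
\]
\end{lemma}

\begin{proof}
Let $d=\nabla\Psi(u')-\nabla\Psi(u)$. By \eqref{bound}, we may assume that $|d|\le\mu^2$ for some $0<\mu\le1/12$. Put $e=v/s$, and choose a unit vector $f\in\R^{n-1}$ orthogonal to $e$. Define
\[
\eta_1=\mu f-16\delta\mu e,\qquad \eta_2=d-\eta_1,\qquad
v_1=s(e+af),\qquad a=\frac{d\cdot e+40\delta\mu}{\mu-d\cdot f}.
\]
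Then $|a|\le2\mu+80\delta\le1$, so $|v_1|\le 2s$. Moreover,
\[
|\eta_1|\le2\mu,\qquad \eta_1\cdot v=-16\Omega\mu,\qquad
|\eta_2|\le3\mu,\qquad \eta_2\cdot v_1=-24\Omega\mu .
\]
Choose $u_1$ with $\nabla\Psi(u_1)=\nabla\Psi(u)+\eta_1$. Lemma \ref{slide} applies to both moves and gives
\[
B(u_1,v)\le B(u,v)+16\Omega\mu,\qquad B(u',v_1)\le B(u_1,v_1)+24\Omega\mu .
\]
By \eqref{lip}, interchanging $v$ and $v_1$ changes $B$ by at most $\Omega|a|$. Hence
\[B(u',v)\le B(u,v)+\Omega(44\mu+160\delta).\]
Let $\mu$ decrease to $|d|^{1/2}$, and then exchange the roles of $u$ and $u'$.
\end{proof}

\begin{theorem}\label{smooth}
Let $n\ge3$. A convex body in $\R^n$ with $C^1$ boundary is generating if and only if it is an MTW body.
\end{theorem}

\begin{proof}
By Proposition \ref{sufficient}, we may assume that $K$ is generating.

\smallskip
\textit{Step 1: $\omega(s)\le Cs^2$.}
Choose $x$ and $v$ with $|v|=s$ realizing $\omega(s)$, and let $\Psi=\Psi_x$. Put
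\[\sigma(u)=B(u,v)+B(u,-v)=\Psi(u+v)+\Psi(u-v)-2\Psi(u).\]
By \eqref{lip}, $|\nabla\Psi(\pm v)|\le\delta$. Lemma \ref{compare} then gives $\sigma(\pm v)\ge\sigma(0)-C\Omega\delta^{1/2}$. Therefore
\[
\omega(2s)\ge\Psi(2v)+\Psi(-2v)=\sigma(v)+2\sigma(0)+\sigma(-v)\ge4\omega(s)-C\delta^{1/2}\omega(8s).
\]
Fix a large $k_0$. Let $A_k=\max_{k_0\le j\le k}4^j\omega(2^{-j})$, and let $\delta_k$ be the value of $\delta$ at $s=2^{-k}$. For $k\ge k_0+3$, we obtain
\[A_k\le(1+C\delta_k^{1/2})A_{k-1}.\]
Since $\delta_k\to0$, this first gives $A_k=O(2^{k/2})$. It follows that $\delta_k=O(2^{-k/2})$. The product $\prod(1+C\delta_k^{1/2})$ thus converges, and $A_k$ is bounded.

\smallskip
\textit{Step 2: $\partial K$ is $C^2$.}
Let $\Psi$ be any graph function and $U=\{|\nabla\Psi|<1/4\}$. By Step 1 and \eqref{bound}, $\Psi$ is locally $C^{1,1}$ in $U$, with bounded Hessian. Divide the estimate of Lemma \ref{compare} by $s^2$ and let $s\to0$. At points where $\nabla\Psi$ is differentiable, we get
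\[
|D^2\Psi(u')-D^2\Psi(u)|\le C|\nabla\Psi(u')-\nabla\Psi(u)|^{1/2}.
\]
Hence $\Psi\in C^2(U)$, and $D^2\Psi=V(\nabla\Psi)$ for a bounded continuous matrix function $V$ on $\{|\theta|<1/4\}$. In particular, $\II_p$ depends only on $p$, even if $F(p)$ is not a point. It is continuous in $p$, and \eqref{chart} holds.

\smallskip
\textit{Step 3: condition \eqref{mtw} holds.}
Let $|z|=1$ and $0\neq p\perp z$. Apply Taylor's formula at a boundary point with normal $p-a\varepsilon z$, where $a$ is fixed and $\varepsilon>0$ is small. It shows that $p-a\varepsilon z$ belongs to $S_{\varepsilon z}$ if $2a>\II_p(z,z)$, and does not if $2a<\II_p(z,z)$. Since $S_{\varepsilon z}$ is closed under addition,
\[\II_{p+p'}(z,z)\le\II_p(z,z)+\II_{p'}(z,z)\qquad(p,p'\perp z).\]
The case $p+p'=0$ is trivial, because $\II\ge0$.

\smallskip
\textit{Step 4: the curvature is positive.}
For unit vectors $\xi\perp\eta$, the bounded function $V(\xi,\xi)$ is convex in the direction $\eta$. Hence, in the sense of distributions,
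\begin{equation}\label{korn}
|\partial_\eta V(\xi,\xi)|\le C\qquad\text{on }\{|\theta|<1/8\}.
\end{equation}
These first-order operators span a finite-dimensional space and form an overdetermined elliptic system. Indeed, suppose that $\zeta\ne0$ and that a symmetric matrix $W$ satisfies $(\zeta\cdot\eta)W(\xi,\xi)=0$ for all $\xi\perp\eta$. Then $W(\xi,\xi)=0$ whenever $\xi$ is not parallel to $\zeta$, so $W=0$.

After multiplying $V$ by a cutoff, its gradient is therefore obtained from bounded, compactly supported functions by Fourier multipliers that are smooth and homogeneous of degree zero. By Calder\'on--Zygmund theory \cite{Ste}, near the origin $\nabla V$ lies in $L^2$ and in $BMO$. In particular, $V$ has a modulus of continuity $Cr\log(1/r)$ there.

Suppose that a principal curvature vanishes at $x$, and take $\Psi=\Psi_x$. Then $V(0)\xi=0$ for some $\xi\neq0$. The curve $\theta(t)=\nabla\Psi(t\xi)$ solves
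\[\dot\theta=V(\theta)\xi,\qquad\theta(0)=0.\]
Osgood's uniqueness theorem forces $\theta\equiv0$. By \eqref{bound}, points where $\nabla\Psi=0$ stay a definite distance from the boundary of the domain, so this holds for all $t\in\R$. Then $K$ contains a line, which is impossible.

\smallskip
\textit{Step 5: $\partial K$ is $C^{2,1}$.}
Near the origin, $\nabla\Psi$ is now a $C^1$ diffeomorphism, so $D^2\Psi=V(\nabla\Psi)\in W^{1,2}$. The tensor $T=D^3\Psi$ is totally symmetric almost everywhere, and
\[T(\xi,\xi,\zeta)=\partial_{V\zeta}V(\xi,\xi).\]
By \eqref{korn}, this is bounded for unit vectors with $V(\xi,\zeta)=0$.

These components control all of $T$. If they vanish, the cubic form $T(\xi,\xi,\xi)$ is constant on the ellipsoid $\{V(\xi,\xi)=1\}$, which is connected because $n-1\ge2$. Being odd, the form is then zero. Since $V$ ranges over a compact set of positive definite matrices, $T$ is bounded.
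\end{proof}

\subsection{The Splitting of Symmetric Generating Sets}
Now let $K=-K$ be generating, so that $h$ is a norm. Define
\[
\Theta(p,q)=h(q)+h(p-q)-h(p)\ge0,\qquad I(p)=\{q:\Theta(p,q)=0\}.
\]
Each $I(p)$ is compact and convex. For small $z$, the support function of $K\cap(K-z)$ is the infimal convolution of the support functions of the two bodies. This gives
\[D_z(p)=\max_q\,[q\cdot z-\Theta(p,q)].\]
Since $\Theta(p,q)\ge2h(q)-2h(p)$, it follows that $D_{\varepsilon z}(p)/\varepsilon\to h_{I(p)}(z)$ as $\varepsilon\downarrow0$. The sublinearity of $D_{\varepsilon z}$ therefore implies
\begin{equation}\label{riesz}
I(p+p')\subset I(p)+I(p').
\end{equation}

Let $\E$ be the set of $p\neq0$ for which $p/h(p)$ is an extreme point of the polar body $\{h\le1\}$. It spans $\R^n$. By symmetry, it is invariant under multiplication by non-zero real numbers. Directly from the definition of an extreme point, $p\in\E$ if and only if $I(p)=[0,p]$, and this holds as soon as $I(p)\subset\R p$. Together with \eqref{riesz}, this gives the following.

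\begin{lemma}\label{meet}
If a subspace $W$ is spanned by elements of $\E$, then $I(p)\subset W$ for all $p\in W$. If two such subspaces meet in a line, then the non-zero vectors of that line belong to $\E$.
\end{lemma}

We now argue as in Birkhoff's decomposition of modular geometric lattices into projective geometries \cite{Bir}.

\begin{theorem}\label{symmetric}
A centrally symmetric convex body is generating if and only if it is a direct sum of MTW bodies and bodies of dimension at most two.
\end{theorem}

\begin{proof}
Such direct sums are generating by Proposition \ref{sufficient} and Lemma \ref{basic}(3). Conversely, let $K=-K$ be generating.

\smallskip
\textit{Step 1: the decomposition.}
Choose a basis $e_1,\dots,e_n$ in $\E$. Join $i$ to $j$ by an edge if $\E$ contains a vector $ae_i+be_j$ with $ab\ne0$. Let $W_1,\dots,W_r$ be the subspaces spanned by the connected components of this graph.

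Suppose that $p=\sum a_le_l\in\E$, with $a_ia_j\neq0$ and $i\neq j$. The vector $a_ie_i+a_je_j$ spans
\[\spn(e_i,e_j)\cap\spn(p,\ e_l:l\neq i,j).\]
By Lemma \ref{meet}, $i$ and $j$ are joined. Thus $\E\subset\bigcup W_k$.

The polar body is the convex hull of its extreme points, so $h(\sum p_k)=\sum h(p_k)$ for $p_k\in W_k$. This means that $K$ is a direct sum of bodies $K_k$ with support functions $h|_{W_k}$. Each $K_k$ is generating. By Theorem \ref{smooth}, it remains to show that $K_k$ has $C^1$ boundary when $\dim W_k\ge3$. Fix such a component, and call its span $W$.

\smallskip
\textit{Step 2: $\E$ contains the rational vectors of $W$.}
Rescale the basis along a spanning tree, so that $e_i-e_j\in\E$ for each edge of the tree. For distinct $i,j,l$, the vector $e_i-e_l$ spans
\[\spn(e_i,e_l)\cap\spn(e_i-e_j,\,e_j-e_l).\]
Hence all the differences $e_i-e_j$ with $i\ne j$ lie in $\E$.

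Let $R_{ij}=\{a:e_i-ae_j\in\E\}$, which contains $0$ and $1$. If $a\in R_{ij}$ and $b\in R_{il}$, then $g=e_i-(a-b)e_j-be_l$ spans
\[\spn(e_i-ae_j,\,e_j-e_l)\cap\spn(e_i-be_l,\,e_j),\]
so $g\in\E$. Intersecting $\spn(g,e_l)$ with $\spn(e_i,e_j)$ shows that $a-b\in R_{ij}$. Since a third index $l$ is always available, every $R_{ij}$ contains the integers. It contains their reciprocals because $a\in R_{ji}\setminus\{0\}$ implies $1/a\in R_{ij}$. Subtracting again, it contains $\mathbb Q$.

Finally, after scaling and relabeling, a non-zero rational vector has the form $g_m=e_1+a_2e_2+\dots+a_me_m$. It spans
\[\spn(g_{m-1},e_m)\cap\spn(e_1+a_me_m,\,e_2,\dots,e_{m-1}),\]
so it lies in $\E$ by induction on $m$.

\smallskip
\textit{Step 3: there are no corners.}
Suppose that $K_k$ has linearly independent outer normals $q,q'\in W$ at one point. Then $h$ is linear on the cone they generate. Choose a linear functional $\ell$ on $W$, with rational coefficients, such that $\ell(q)>0>\ell(q')$. After rescaling $q'$, we may assume that $\ell(q+q')=0$.

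By Step 2, $\ker\ell$ is spanned by elements of $\E$. Lemma \ref{meet} then gives $q\in I(q+q')\subset\ker\ell$, a contradiction. So every boundary point of $K_k$ has a unique supporting hyperplane, and $\partial K_k$ is $C^1$.
\end{proof}

\section{Applications}

\subsection{Eggleston's Problem}
Let $\|\cdot\|$ be a norm with unit ball $K$. A convex set $X$ of diameter one has \textit{constant width} if $X-X=K$. By Zorn's lemma, every set of diameter at most one lies in a complete set of diameter one.

\begin{theorem}\label{perfect}
For a strictly convex norm on $\R^n$ with $n\ge3$ and unit ball $K$, the following are equivalent.
\begin{enumerate}
\item The norm is perfect.
\item $K$ is generating.
\item $K$ is an MTW body.
\end{enumerate}
\end{theorem}

\begin{proof}
A strictly convex body is not a non-trivial direct sum, so (2) and (3) are equivalent by Theorem \ref{symmetric}.

The implication from (2) to (1) is classical \cite{Mae,Sal}. A complete set $X$ of diameter one equals $\bigcap_{x\in X}(K+x)$, so $K=X+L$ for some $L$. If $l\in L$, then $-l$ is within distance one of every point of $X$, and hence lies in $X$. Thus $K\subset X-X\subset K$.

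Now assume (1). The first step below is a form of Karasev's criterion \cite{Kar}, and we include its proof.

\smallskip
\textit{Step 1: nearby normals.}
Let $x_0,x_1\in\partial K$ with $\|x_0-x_1\|\le1$, and put $M=(K-x_0)\cap(K-x_1)$. For $p\ne0$, let $b$ be the unique point of $M$ that maximizes $p$, and put $Z=M\cap(b+\frac12K)$.

The set $Z\cup\{-x_0,-x_1\}$ has diameter at most one. So it lies in a complete set $X$ of diameter one, and $X\subset M$. Since $X-X=K$, we can write $x(p)=b-c$ with $c\in X$. Hence
\[Z-b+x(p)\subset K.\]
For $q$ near $p$, the maximizer of $q$ on $M$ lies in $Z$. Therefore
\begin{equation}\label{support}
h(q)-h_M(q)\ge q\cdot(x(p)-b),
\end{equation}
with equality at $q=p$. The continuous function $h-h_M$ thus has a local supporting linear function at every $p\ne0$, so it is convex. It follows that \eqref{support} holds for all $q$, which means that $M-b+x(p)\subset K$.

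Suppose that $p_0,p_1\in S_z$ are non-zero and that $\|x(p_0)-x(p_1)\|\le1$. Apply the above with $x_i=x(p_i)$ and $p=p_0+p_1$. Then $b=0$ and $z\in M$, so $p_0+p_1\in S_z$.

\smallskip
\textit{Step 2: arbitrary normals.}
Let $z\ne0$, with $K\cap(K-z)$ non-empty. Choose coordinates in which $z$ points vertically upward, and let $\Psi$ be the graph function. By strict convexity, every non-zero element of $S_z$ is a positive multiple of some $(\theta,-1)$. The set of these $\theta$ is the subdifferential image $\partial\Psi(Y)$, where $Y$ is the projection of $K\cap(K-z)$.

The set $Y$ is compact and convex, and it lies in the interior of the domain of $\Psi$. There $\partial\Psi$ is upper semicontinuous with compact convex values, so $\partial\Psi(Y)$ is compact and connected. By Step 1 and the continuity of $x(p)$, it is locally convex. The Tietze--Nakajima theorem states that a closed, connected, locally convex subset of Euclidean space is convex \cite{Val}. Hence $S_z$ is convex, and Lemma \ref{basic}(2) gives (2).
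\end{proof}

In particular, a strictly convex norm in dimension at least three is not perfect if its unit sphere has even one point where the curvature degenerates or fails to exist. This covers the norms $\ell_p^n$ with $1<p<\infty$ and $p\ne2$.

\subsection{Examples}
For the Euclidean ball, $\II_p(z,z)=|p||z|^2$. Along a great circle in $z^\perp$, condition \eqref{mtw} reads $\varphi''+\varphi\ge0$, where $\varphi=\II_p(z,z)$. The ball satisfies this strictly. So every body whose support function is sufficiently $C^4$-close to that of the ball is generating; compare \cite{Iva}. A less regular perturbation shows that Theorem \ref{smooth} cannot be improved.

\begin{example}[A generating body that is not $C^3$]
For small $\varepsilon>0$, the function
\[h(p)=|p|-\varepsilon\,|p_n|^3/|p|^2\]
is the support function of a symmetric MTW body whose boundary is not $C^3$.
\end{example}

Away from the origin, $h$ is $C^{2,1}$ but not $C^3$. On each closed half-sphere it is a small smooth perturbation of $|p|$, so $\varphi''+\varphi>0$ off the equator. As $p_n$ increases through zero on the unit sphere, $D^3h$ jumps by $-12\varepsilon\,e_n^{\otimes3}$, where $e_n$ is the last standard basis vector.

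By \eqref{legendre}, the derivative of $\II_p(z,z)$ in a direction $q\perp z$ is $-D^3h(\eta,\eta,q)$, where $D^2h(p)\eta=z$. For $q_n>0$, this jumps by $12\varepsilon\eta_n^2q_n\ge0$. So \eqref{mtw} holds along great circles that cross the equator, and along the remaining ones by continuity.

\smallskip
Strict convexity cannot be dropped from Theorem \ref{perfect}. Perfect norms obtained by truncating a cube are known (see \cite{NV,MS}), and we check one here.

\begin{example}[A perfect norm that is not generating]
Let
\[K=[-1,1]^3\cap\{|x_1+x_2+x_3|\le5/2\}.\]
\end{example}

Every set of diameter at most one lies in a translate of
\[X_\alpha=[0,1]^3\cap\{\alpha\le x_1+x_2+x_3\le\alpha+5/2\}\]
for some $0\le\alpha\le1/2$. We have $X_\alpha-X_\alpha\subset K$. Equality holds because, up to sign and permutation, the vertices of $K$ are
\[(1,1,0)-(0,0,1)\qquad\text{and}\qquad(1,1,\alpha+\tfrac12)-(0,0,\alpha).\]
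So the norm is perfect. Since $K$ is a polytope and not a prism, Theorem \ref{symmetric} shows that it is not generating.

\section{Open questions}

\subsection{Generating Sets without Symmetry}
The inclusion \eqref{riesz} holds for every generating body. Without symmetry, however, $\E$ is invariant only under positive scalars, and the projective argument does not apply. It would be interesting to know whether a strictly convex generating body of dimension at least three can have a corner.

\subsection{Perfect Norms with Flat Faces}
The truncated cube shows that perfect norms with large faces need not split. Is there a structure theorem for them? As a first case, must a perfect norm with $C^1$ unit sphere be strictly convex when $n\ge3$?

\subsection{Flows of Generating Sets}
Khan and Zheng \cite{KZh} proved that K\"ahler--Ricci flow preserves non-positive anti-bisectional curvature. Condition \eqref{mtw} concerns only orthogonal pairs and is affinely invariant, which suggests studying it under the affine normal flow. If that flow preserves the generating property, it would deform every generating body to an ellipsoid, after normalization, through MTW bodies.

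\end{document}
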